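\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bj}{{\bf j}}
\newcommand{\dn}{\partial_{\bf n}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\erfc}{erfc}
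\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Fine asymptotics of the eigenvalue density\\ of random normal matrices: general droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalue density of random normal matrices near the boundary of the droplet. At every smooth boundary point, whatever the shape of the rest of the droplet, the error function law holds with the optimal rate $N^{-1/2}\log N$, and the first correction is universal up to a translation. For smooth non-critical droplets with any number of components and holes we obtain an expansion to all orders. The translation is then given by the mean of a discrete Gaussian vector. When the limiting density is constant we also find the second correction. This extends the formula of Lee and Riser from the ellipse to droplets of arbitrary topology, and shows how their universality conjecture must be modified for disconnected droplets. The potential need not be real analytic.
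\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $n$ particles in the complex plane be distributed according to the Gibbs measure
$$\frac1{{\cal Z}_n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^n\ee^{-NV(z_j)}\dd A(z_j),$$
where $\dd A$ is the area measure. This is the law of the eigenvalues of a random normal matrix with potential $V$. We let $n$ and $N$ grow with $T=n/N$ fixed. Let $\cP_n$ be the space of polynomials of degree less than $n$, with the norm of $L^2(\ee^{-NV}\dd A)$, and let $p_0,\dots,p_{n-1}$ be an orthonormal basis. The averaged density, normalized to have mass $T$, is
$$\rho_n(z)=\frac1N\sum_{j=0}^{n-1}|p_j(z)|^2\ee^{-NV(z)}.$$

The potential $V:\CC\to\RR\cup\{+\infty\}$ is lower semicontinuous, finite on some open set, and satisfies $\liminf_{z\to\infty}V(z)/\log|z|^2>T$. The equilibrium measure $\mu$ minimizes $\iint\log|z-w|^{-1}\dd\mu\,\dd\mu+\int V\dd\mu$ among positive measures of mass $T$. Its support $K$ is the {\em droplet}. {\em We assume throughout that $V$ is H\"older continuous in a neighborhood of $K$.} For a suitable constant, the function
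$$\check V(z)=2\int\log|z-w|\,\dd\mu(w)+{\rm const}$$
is continuous, equals $V$ on $K$, and satisfies $\check V\le V$ almost everywhere \cite{ST}.

A point $z_0\in\partial K$ is {\em regular} if, near $z_0$, the potential is $C^\infty$, the function $\varrho=\partial\dbar V$ is positive, and $K$ coincides with the closure of a $C^\infty$ Jordan domain. The {\em droplet is regular} if all its boundary points are regular and $V>\check V$ off $K$. At a regular point, $\bn$ is the outward unit normal, $s$ is the arclength in the direction $\bt=i\bn$, and $\kappa=\partial_s\arg\bn$ is the curvature. We put
$$L=\log\varrho,\qquad z_\xi=z_0+\frac{\xi\,\bn}{\sqrt{N\varrho(z_0)}},\qquad\la\xi\ra=\sqrt{1+\xi^2},\qquad \xi\in\RR.$$
Geometric quantities written without an argument are evaluated at $z_0$.

For $V=|z|^2-t\re z^2$, $0\le t<1$, the droplet is an ellipse and $\varrho=1$. Lee and Riser \cite[Theorem 1.1]{LR} proved that, for $0<\nu<1/6$ and $|\xi|<N^\nu$,
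\begin{equation}\label{eq:LR}
\begin{split}
\rho_n(z_\xi)={}&\frac{\erfc(\sqrt2\xi)}{2\pi}+\frac{\ee^{-2\xi^2}}{\sqrt{2\pi^3}}\bigg\{\frac{\kappa(\xi^2-1)}{3\sqrt N}\\
&+\frac1N\bigg(\kappa^2\frac{2\xi^5-8\xi^3+3\xi}{18}+\Big(\frac{(\partial_s\kappa)^2}{9\kappa^2}-\frac{\partial_s^2\kappa}{12\kappa}\Big)\xi\bigg)\bigg\}+\OO(N^{-3/2+9\nu}).
\end{split}
\end{equation}
They conjectured that the term of order $N^{-1/2}$ is the same for general droplets with real analytic boundary.

Much has since been proved for real analytic potentials with regular droplets. The leading term is due to Hedenmalm and Wennman \cite{HW} for one boundary curve, and to Cronvall and Wennman \cite{CW} for several components. For simply connected droplets Ameur \cite{Am}, building on Charlier \cite{Ch}, found the first correction, and so confirmed the conjecture in that case when $\varrho$ is constant. In their work on the free energy of connected droplets, Byun, Hedenmalm, Wennman and Yoo \cite[Theorem 3.1 and Remark 3.2]{BHWY} expand the density to higher orders; the $N^{-1}$ term involves a Schwarzian derivative. For rotationally symmetric disconnected droplets, Ameur, Charlier and Cronvall \cite{ACC} found that the first correction oscillates with $N$.

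Our first theorem assumes regularity at a single point. Elsewhere the droplet may have cusps, double points or infinitely many components, and $V$ may touch $\check V$ outside $K$.

\begin{thm}\label{thm1}
Let $z_0\in\partial K$ be a regular point. There are real numbers $b_N=\OO(\log N)$ such that, for all $\varepsilon>0$ and $0<\nu<1/6$,
\begin{equation}\label{eq:thm1}
\begin{split}
\frac{\rho_n(z_\xi)}{\varrho}=\frac{\erfc(\sqrt2\xi)}{2\pi}&+\frac1{\sqrt{N\varrho}}\bigg[\frac{\dn L}{2\pi}\,\xi\erfc(\sqrt2\xi)+\frac{\ee^{-2\xi^2}}{\sqrt{2\pi^3}}\Big(\frac{\kappa-\dn L}3\,\xi^2+b_N\Big)\bigg]\\
&+\OO\big(N^{-1+\varepsilon}\la\xi\ra^6\big),
\end{split}
\end{equation}
uniformly over $|\xi|\le N^\nu$. The bound on $b_N$ cannot be improved, even if $K$ is a disk and $V=|z|^2$ near $K$.
\end{thm}

\begin{remark}
Changing $b_N$ amounts to translating the profile by $\OO(N^{-1}\log N)$ in the $z$-plane. When $\varrho=1$, the conjectured first correction therefore holds at every regular point up to such a translation. As far as we know, even the leading term of \eqref{eq:thm1} is new under local assumptions.
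\end{remark}

Now let the droplet be regular, with components $K_1,\dots,K_q$ of masses $\tau_j=\mu(K_j)$. For a function $f$ on $\partial K$, let $f^H$ be its bounded harmonic extension to $\CC\setminus K$. Let $\omega_j$ be the extension of the indicator of $\partial K_j$, and define
$$\bw=(\dn\omega_1,\dots,\dn\omega_q),\qquad
\sC_{ij}=\frac1{4\pi}\int_{\CC\setminus K}\nabla\omega_i\cdot\nabla\omega_j\,\dd A=-\frac1{4\pi}\int_{\partial K_i}\dn\omega_j\,\dd s.$$
The vector $\bw$ lies in $\RR^q_0=\{x\in\RR^q:\sum x_j=0\}$. The capacitance matrix $\sC$ is positive definite on $\RR_0^q$, and $\sC^{-1}$ is its inverse there. For $\alpha\in\RR^q$ with $\sum\alpha_j\in\ZZ$, let $X$ be the discrete Gaussian vector with
\begin{equation}\label{eq:X}
{\rm Prob}(X=x)\propto\ee^{-\frac12x\cdot\sC^{-1}x},\quad x\in(\ZZ^q-\alpha)\cap\RR^q_0,\qquad\text{and let}\quad Y(z)=-\tfrac12\,\bw(z)\cdot\sC^{-1}X.
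\end{equation}
Thus $Y/2\pi$ is the charge density on $\partial K$ when the $K_j$ are conductors with charges $X_j$. The normalizing constant in \eqref{eq:X} is a Riemann theta function of $\alpha$, up to a Gaussian factor.

\begin{thm}\label{thm2}
Let the droplet be regular, and let $0<\nu<1/6$. There are polynomials $P_j,Q_j$ of degree at most $3j$ such that, for every $m\ge1$,
\begin{equation}\label{eq:thm2}
\rho_n(z_\xi)=\sum_{j=0}^{m-1}N^{-j/2}\Big(P_j(\xi)\erfc(\sqrt2\xi)+Q_j(\xi)\ee^{-2\xi^2}\Big)+\OO\big(N^{-m/2}\la\xi\ra^{3m}\big),
\end{equation}
uniformly over $|\xi|\le N^\nu$ and $z_0\in\partial K$. The coefficients of these polynomials depend on $z_0$ and are uniformly bounded. Those of $P_j$ do not depend on $N$, and those of $Q_j$ depend on $N$ only through $N\tau$ modulo $\ZZ^q$. The terms $j=0,1$ are given by \eqref{eq:thm1} with
\begin{equation}\label{eq:b}
b_N=-\frac\kappa3-\frac5{12}\dn L+\frac14\dn L^H+\EE Y,\qquad\text{where}\quad\alpha=N\tau+\frac1{8\pi}\int_{\partial K}L\,\bw\,\dd s.
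\end{equation}
\end{thm}

For $q=1$ we have $Y=0$, and \eqref{eq:b} is the formula of \cite{Am}. To state the second correction, let $\sH$ be the boundary Poisson kernel, so that $\dn f^H(z)=\int\sH(z,w)f(w)\dd s(w)$ when $f$ vanishes near $z$. Put
$$\cB(z)=\lim_{\partial K\ni w\to z}\Big(\pi\sH(z,w)-\frac1{|z-w|^2}\Big)+\frac14\,\bw(z)\cdot\sC^{-1}\bw(z).$$

\begin{thm}\label{thm3}
Let the droplet be regular, let $\varrho=1$ near $\partial K$, and let $0<\nu<1/6$. With $\alpha=N\tau$ in \eqref{eq:X},
\begin{equation}\label{eq:thm3}
\begin{split}
\rho_n(z_\xi)={}&\frac{\erfc(\sqrt2\xi)}{2\pi}+\frac{\ee^{-2\xi^2}}{\sqrt{2\pi^3}}\bigg\{\frac1{\sqrt N}\Big(\kappa\frac{\xi^2-1}3+\EE Y\Big)\\
&+\frac1N\Big(\kappa^2\frac{2\xi^5-8\xi^3+3\xi}{18}+\kappa\,\EE Y\,\frac{2\xi^3-3\xi}3+\big(\EE (Y^2)-\cB\big)\xi\Big)\bigg\}+\OO(N^{-3/2}),
\end{split}
\end{equation}
uniformly over $|\xi|\le N^\nu$ and $z_0\in\partial K$.
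\end{thm}

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm3}, the conjectured first correction is valid at $z_0$ if and only if $\EE Y(z_0)\to0$. This is the case whenever $z_0$ borders a simply connected component of $\widehat\CC\setminus K$. If $q=2$ and $z_0$ borders the doubly connected component, it is the case if and only if $\tau_1=\tau_2$.
\end{cor}

The proofs use no asymptotics of orthogonal polynomials. We parametrize $\partial K$ by the arclength of the metric $2\varrho|\dd z|^2$. The weight near the boundary then becomes almost translation invariant, and a Bargmann transform turns the projection onto $\cP_n$ into a perturbation of a Szeg\H o projection. The Bargmann transform was used for the limiting kernel in \cite{HH,CW}, and the correction of approximate polynomials by H\"ormander's estimate follows \cite{HW}. Szeg\H o kernels appear in the long range boundary correlations of \cite{AC1}. Discrete Gaussian laws are known for multi-cut gases on the line \cite{BG} and for certain ring-shaped gaps in the plane \cite{ACC,AC2}.

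Section \ref{sec:def} fixes the notation, and Section \ref{sec:red} reduces the problem to the boundary. Theorem \ref{thm1} is proved in Section \ref{sec:local}. Section \ref{sec:szego} computes the Szeg\H o kernel near the diagonal. Theorems \ref{thm2} and \ref{thm3} and the corollary are proved in Section \ref{sec:global}. Section \ref{sec:disc} contains examples and the number of particles outside $K$.

\section{Definitions and basic facts}\label{sec:def}

We write $h=N^{-1/2}$. A quantity is {\em negligible} if it is $\OO(N^{-m})$ for every $m$, and $\approx$ means equality up to a negligible error (in norm, for vectors and operators). If each derivative of a function is bounded by a power of $N$ and the function is negligible in $L^2$, then by interpolation all its derivatives are uniformly negligible.

\begin{lemma}\label{lem:basic}
For large $N$ the following hold.

{\rm(a)} $|p|\le N^C\ee^{N\check V/2}\|p\|$ on $\CC$, for all $p\in\cP_n$.

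{\rm(b)} Let $\tilde q$ be a smooth function which is $\OO(|z|^{n-1})$ at infinity, with $\dbar\tilde q$ supported in a fixed compact set. Some $p\in\cP_n$ satisfies $\|\tilde q-p\|^2\le C\int|\dbar\tilde q|^2\ee^{-N\check V}\dd A$.
\end{lemma}

\begin{proof}
(a) By H\"older continuity, $NV$ varies by $\OO(1)$ on disks of radius $N^{-C}$ centered on $K$. The sub-mean value inequality gives the bound on $K$, and the weighted Bernstein--Walsh inequality \cite[Theorem III.2.1]{ST} extends it to $\CC$.

(b) For subharmonic $\phi$, H\"ormander's estimate \cite[Theorem 4.2.6]{Ho} gives a solution of $\dbar y=\dbar\tilde q$ with
$$\int|y|^2\ee^{-\phi}(1+|z|^2)^{-1}\dd A\le\int|\dbar\tilde q|^2\ee^{-\phi}(1+|z|^2)\,\dd A.$$
Take $\phi=N\check V$, which grows like $2n\log|z|$. The entire function $\tilde q-y$ then has degree less than $n$. Finally $\ee^{-NV}\le C\ee^{-N\check V}(1+|z|^2)^{-1}$ almost everywhere, by the growth condition.
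\end{proof}

Near a regular point $\check V$ is Lipschitz, so Cauchy's estimates give bounds like (a) for each derivative of $p$.

\subsection{Coordinates near the boundary}

We treat two settings together.
\begin{itemize}
\item[(L)] The point $z_0$ is regular. We choose a small closed smooth Jordan domain $K'$ that coincides with $K$ near $z_0$, and near which $V$ is smooth and $\varrho>0$.
\item[(G)] The droplet is regular, and $K'=K$.
\end{itemize}
Let $\Gamma=\partial K'$ and $\cD=\widehat\CC\setminus K'$. A smooth function is {\em flat} if it vanishes to infinite order on $\Gamma$, and {\em almost holomorphic} if its $\dbar$-derivative is flat. By Borel's lemma, every smooth function on $\Gamma$ has an almost holomorphic extension.

Put $a=\sqrt{2\varrho}$, and parametrize each curve of $\Gamma$ by $\theta\in\RR/\ell\ZZ$, where $\dd\theta=a\,\dd s$. The period $\ell$ depends on the curve. An almost holomorphic extension $\zeta=r+i\theta$ of $i\theta$ gives coordinates on a collar $|r|\le\delta$, with $r>0$ in $\cD$. Write $\dd A=J\,\dd r\,\dd\theta$, so that $J=a^{-2}$ on $\Gamma$. Let $\Phi$ be an almost holomorphic extension of $1/a$. Let $\chi_0(r)$ be a cutoff that equals $1$ for $|r|\le\delta/2$ and is supported in $|r|<\delta$.

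In (L) we take $\theta(z_0)=0$, and $\delta$ so small that $K=K'$ in the box $|r|\le\delta$, $|\theta|\le3\delta$. We fix an almost holomorphic $\chi$ that equals $1$ for $|\theta|\le2\delta$ and $0$ for $|\theta|\ge3\delta$. In (G) we put $\chi=1$.

Off $K$ write $\check V=2\re g$, with $g$ holomorphic and multivalued. By boundary regularity for the Dirichlet problem, $g$ is smooth up to regular arcs. Extend it smoothly across them, and put $\Omega=V-2\re g$. On the boundary $\Omega=0$. Moreover $\dn\Omega\ge0$ because $V\ge\check V$, and $\dn\Omega\le0$ because $\check V$ is subharmonic. Since $\partial\dbar\Omega=\varrho$ on the boundary, we get
\begin{equation}\label{eq:Omega}
\Omega=r^2+\OO(r^3).
\end{equation}
In (L) we fix a branch of $g$ in the box, and continue $\Omega$ smoothly to the whole collar subject to \eqref{eq:Omega}. We may assume that $\Omega\ge r^2/2$ and $\Phi\ne0$ on the collar.

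\subsection{The Szeg\H o projection}

In (G), choose interior points $o_j\in K_j$ and set $\varpi_\beta(z)=\prod_j(z-o_j)^{-\beta_j}$ for $\beta\in\RR_0^q$. If $\beta\equiv N\tau$ modulo $\ZZ^q$, then $\ee^{-Ng}$ and $\varpi_\beta$ have the same monodromy in $\cD$. We take such a $\beta$ in a fixed bounded fundamental domain. All estimates will be uniform in $\beta$. In (L) we put $\beta=0$ and $\varpi_\beta=1$.

Let $\cF_\beta$ consist of the products of $\varpi_\beta$ with smooth functions on $\overline\cD$ that vanish at $\infty$. Let $L^2(\Gamma)$ be the space of functions with the monodromy of $\varpi_\beta$ that are square integrable for $\dd\theta$. It has the orthonormal basis $e_k=\ell^{-1/2}\ee^{ik\theta}$ of eigenfunctions of $D=-i\partial_\theta$. Here the {\em frequency} $k$ runs over a translate of $(2\pi/\ell)\ZZ$, one for each curve. We use two orthogonal projections:
$$\Pi={\bf 1}(D<0),\qquad S=\text{the projection onto }\ \cH={\rm clos}\{\Phi y|_\Gamma:\ y\in\cF_\beta\text{ holomorphic}\}.$$
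An operator is {\em smoothing} if its kernel is smooth, that is, if its matrix entries are $\OO((1+|k|+|k'|)^{-m})$ for all $m$. The commutator of $\Pi$ with a smooth function is smoothing.

\begin{lemma}\label{lem:S}
{\rm(a)} If $y\in\cF_\beta$ is supported in the collar, then $\|(1-S)\Phi y\|\le C\sup_\cD|\dbar y|$.

{\rm(b)} The operator $S-\Pi$ is smoothing.
\end{lemma}

\begin{proof}
For (a), subtract from $y$ the product of $\varpi_\beta$ and the Cauchy transform of $\dbar y/\varpi_\beta$ over $\cD$.

For $k<0$, apply (a) to $y=\chi_0\ee^{k\zeta}/\Phi$. Since $|\dbar y|\le C_m\la k\ra r^m\ee^{kr}$ for all $m$, the norm $\|(1-S)e_k\|$ decays faster than any power of $k$. For $k\ge0$ and holomorphic $y\in\cF_\beta$, apply Stokes' theorem in $\cD$ to $y\,\Phi\chi_0\ee^{-k\zeta}\partial\zeta\,\dd z$. This gives
$$|\la\Phi y,e_k\ra|\le C_m\la k\ra^{-m}\int_{0<r<\delta}|y|\,\dd A\le C'_m\la k\ra^{-m}\|y\|_{L^2(\Gamma)},$$
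where the last step uses that $|y|$ is subharmonic. Hence $\|(S-\Pi)e_k\|=\OO(\la k\ra^{-m})$ for all $k$ and $m$. As $S-\Pi$ is self-adjoint, (b) follows.
\end{proof}

\section{Reduction to the boundary}\label{sec:red}

Put $x=r/h$. For a function $p$ define
$$v_p(x,\theta)=h^{1/2}\ee^{-x^2/2}\,\Phi\,p\,\ee^{-Ng},\qquad W(x,\theta)=\ee^{x^2-N\Omega}J/|\Phi|^2.$$
Then, in the collar in (G) and in the box in (L),
\begin{equation}\label{eq:iso}
|p|^2\ee^{-NV}\dd A=|v_p|^2\,W\,\dd x\,\dd\theta.
\end{equation}
By \eqref{eq:Omega}, $W$ is a smooth function of $(hx,hx^3,\theta)$ that equals $1$ at $(0,0,\theta)$. Let $\lambda=c\,h^{-1/3}$, with $c>0$ so small that $|W-1|\le1/2$ on the strip $\Sigma=\{|x|\le\lambda\}$. Redefine $W$ to be $1$ for $|x|>\lambda$. There are polynomials $W_j$ in $x$, of degree at most $3j$ and with $W_0=1$, such that
\begin{equation}\label{eq:W}
\Big|\partial_\theta^l\Big(W-\sum_{j<m}h^jW_j\Big)\Big|\le C_{l,m}\,h^m\la x\ra^{3m},\qquad x\in\RR.
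\end{equation}
On $\Sigma$ this is Taylor's formula. Off $\Sigma$ it holds because $h\la x\ra^3\ge c^3$. On $\Sigma$ we have $|r|\le cN^{-1/3}$, so flat functions are negligible there.

Let $\gamma(x)=\pi^{-1/4}\ee^{-x^2/2}$. The Bargmann transform
$$(Ud)(x,\theta)=\sum_k\la d,e_k\ra\,\gamma(x-hk)\,e_k(\theta)$$
is an isometry of $L^2(\Gamma)$ into $L^2(\RR\times\Gamma)$. For $w=(x,\theta)$ define the vector $u_w$ by $(Ud)(w)=\la d,u_w\ra$. Then
\begin{equation}\label{eq:uw}
\|\la hD\ra^lu_w\|\le C_l\,h^{-1/2}\la x\ra^l,\qquad l\ge0.
\end{equation}
We define the map $\cC:\cP_n\to L^2(\Gamma)$ and two operators on $L^2(\Gamma)$ by
$$\cC p=U^*({\bf 1}_\Sigma\,\chi v_p),\qquad\sK=\cC\cC^*,\qquad G=U^*WU.$$
By \eqref{eq:iso} and the bounds on $W$, all three are bounded uniformly in $N$.

\subsection{From polynomials to boundary functions}

\begin{lemma}\label{lem:an}
Uniformly over $p\in\cP_n$ with $\|p\|=1$:

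{\rm(a)} $\chi v_p\approx U\cC p$, uniformly on $|x|\le\lambda/2$;

{\rm(b)} ${\bf 1}(D\ge N^\varepsilon)\,\cC p\approx0$ for each $\varepsilon>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(a), each derivative of $v=\chi v_p$ is bounded on $\Sigma$ by a power of $N$. Since $\zeta,\chi,\Phi,g$ are almost holomorphic, $(\partial_x+x-hD)v$ is negligible on $\Sigma$, with its derivatives. The Fourier coefficients of $v$ therefore satisfy $v_k=\OO(N^C\la k\ra^{-2})$ and $v_k'+(x-hk)v_k=\OO(N^{-m}\la k\ra^{-2})$ for every $m$. Let $x_k$ be the point of $[-\lambda,\lambda]$ nearest to $hk$. The function $\gamma(x-hk)$ decreases as $x$ moves away from $x_k$ in $[-\lambda,\lambda]$. Integrating from $x_k$ we get
\begin{equation}\label{eq:ode}
v_k(x)=v_k(x_k)\frac{\gamma(x-hk)}{\gamma(x_k-hk)}+\OO(N^{-m}\la k\ra^{-2}),\qquad|x|\le\lambda.
\end{equation}
If $|hk|\le3\lambda/4$, the function $\gamma(x-hk)$ has negligible mass outside $[-\lambda,\lambda]$, so $v_k\approx(U\cC p)_k$. If $|hk|>3\lambda/4$, both sides are negligible for $|x|\le\lambda/2$, because the quotient in \eqref{eq:ode} and $\gamma(x-hk)$ are at most $\ee^{-\lambda^2/32}$ there. The errors are summable in $k$, which proves (a).

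For (b) put $y=\chi\Phi p\,\ee^{-Ng}$. For $0\le r\le\delta$, both $y$ and its gradient are $\OO(N^C)$ by Lemma \ref{lem:basic}(a). Hence $\partial_ry_k-ky_k=\OO(N^Cr^m)$ for all $m$. For $k\ge N^\varepsilon$ and $0\le r\le h\lambda$, integration from $r=\delta$ gives
$$y_k(r)=\OO\big(N^C(\ee^{-k\delta/2}+(r+1/k)^m)\big).$$
So $v_k(x_k)$ is negligible, uniformly in these $k$. It is also $\OO(N^C\la k\ra^{-2})$, and \eqref{eq:ode} gives (b).
\end{proof}

We apply (a) to the orthonormal basis and use \eqref{eq:iso}. If $z$ has coordinates $w=(x,\theta)$, with $|x|\le\lambda/2$ and $\chi(z)=1$, then
\begin{equation}\label{eq:rho}
\rho_n(z)\approx\frac{hW}{J}\,\la\sK u_w,u_w\ra.
\end{equation}

\subsection{From boundary functions to polynomials}

An $N$-dependent vector $d$ is {\em moderate} if there are $C$ and $\nu<1/6$ such that $\|\la hD\ra^ld\|=\OO(N^{C+\nu l})$ for all $l\ge0$. The part of a moderate vector with $|hk|\ge\lambda/4$ is negligible.

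\begin{lemma}\label{lem:syn}
Let $d$ be moderate, and in {\rm(L)} let it be negligible for $|\theta|\ge\delta$. Then $\sK Gd\approx d$ in each of the following cases.

{\rm(a)} ${\bf 1}(D>-N^\varepsilon)\,d\approx0$ for some $\varepsilon>0$.

{\rm(b)} $d=\ee^{(hD)^2/2}f$, where $f$ has only frequencies $|k|\le N^{1/4}$ and $f\approx Sf$. In {\rm(L)} we also assume that the holomorphic $y\in\cF_\beta$ with $\Phi y|_\Gamma=Sf$ is negligible outside each fixed neighborhood of $z_0$.
\end{lemma}

\begin{proof}
We discard the frequencies with $|hk|\ge\lambda/4$ and, in (a), those above $-N^\varepsilon$. Then $Ud$ is negligible for $|x|\ge\lambda/2$. In (L) it is also negligible for $|\theta|\ge2\delta$, since $U$ acts in $\theta$ by convolution with a modulated Gaussian of width $h$. The function
$$F=\ee^{x^2/2}Ud=\pi^{-1/4}\ell^{-1/2}\sum_k\la d,e_k\ra\,\ee^{-(hk)^2/2}\,\ee^{k\zeta}$$
is holomorphic in $\zeta$. Let $\chi_1(x)$ be a cutoff that equals $0$ for $x\le-\lambda$ and $1$ for $x\ge-\lambda/2$. We construct a single-valued function $\tilde q=h^{-1/2}\ee^{Ng}\tilde y$ such that
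\begin{equation}\label{eq:three}
v_{\tilde q}\approx Ud\ \text{ on }\Sigma,\qquad\|\tilde q\,{\bf 1}_{\CC\setminus\Sigma}\|\approx0,\qquad\sup|\dbar\tilde q|\,\ee^{-N\check V/2}\approx0.
\end{equation}

In case (a) take $\tilde y=\chi\chi_0\chi_1F/\Phi$. For $r\ge0$ we have $|\dbar\tilde y|\le C_mN^Cr^m\ee^{-N^\varepsilon r}$ for all $m$, which is negligible.

In case (b), Lemma \ref{lem:S}(b) shows that the $m$-th derivative of $Sf$ is $\OO(N^{C+m/4})$. By the maximum principle for the derivatives of $y/\varpi_\beta$, the same bound holds for the derivatives of $y$ in the outer half of the collar. It also holds for those of $F$ on $\Sigma$. Both $\Phi y$ and $\pi^{1/4}F$ satisfy $\partial_r^j=D^j$ on $\Gamma$, and their boundary values $Sf$ and $f$ differ negligibly. Since $r\le cN^{-1/3}$ on $\Sigma$, Taylor's formula in $r$ shows that $\Phi y\approx\pi^{1/4}F$ for $0\le x\le\lambda$. Take $\tilde y=\chi_1F/\Phi$ for $x\le0$ and $\tilde y=\pi^{-1/4}y$ beyond $x=1$, joined by a partition of unity. In (L), multiply this by $\chi\chi_0$. Again $\dbar\tilde y$ is negligible in $\cD$.

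In both cases the first relation in \eqref{eq:three} holds by construction. The second holds because $|\tilde q|^2\ee^{-NV}=h^{-1}|\tilde y|^2\ee^{-N\Omega}$, where $\tilde y=\OO(N^C)$ in $\cD$ and $N\Omega\ge\lambda^2/2$ in the collar beyond $\Sigma$. In (G) we also use that $\Omega\ge c'\log(2+|z|)$ in $\cD$ off the collar, for some $c'>0$. It remains to check the third relation inside $K$. There $\ee^{-N\Omega/2}\le C\ee^{-x^2/2}$ on $\Sigma$, and each term of $\dbar\tilde q$ either has a flat factor or is supported in $x\le-\lambda/2$, where $Ud$ is negligible.

Lemma \ref{lem:basic}(b) now gives $p_d\in\cP_n$ with $p_d\approx\tilde q$. By \eqref{eq:three}, $\cC p_d\approx U^*Ud=d$. For $p\in\cP_n$ of norm one, \eqref{eq:iso} and Lemma \ref{lem:an}(a) give
$$\la p_d,p\ra\approx\int_\Sigma Ud\ \overline{\chi v_p}\ W\,\dd x\,\dd\theta\approx\la Gd,\cC p\ra.$$
Thus $p_d\approx\cC^*Gd$, and applying $\cC$ finishes the proof.
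\end{proof}

\subsection{Expansion of operators}

Let $\Psi_m$ be the class of finite sums of operator families $A$, each of which satisfies, for some $j\ge m$,
$$\|\la hD\ra^lAd\|\le C_l\,h^j\|\la hD\ra^{l+3j}d\|,\qquad l=0,1,2,\dots$$
Then $\Psi_m\Psi_{m'}\subset\Psi_{m+m'}$, and these operators preserve moderate vectors. By \eqref{eq:uw},
\begin{equation}\label{eq:rem}
\|Au_w\|=\OO(h^{m-1/2}\la x\ra^{3m}),\qquad A\in\Psi_m,\quad|x|\le\lambda.
\end{equation}
We call $A$ {\em expandable} if
$$A\sim\sum_{j\ge0}h^j\Big(a_j(\theta,hD)\,\Pi+\tilde a_j(\theta,hD)(1-\Pi)+R_j\Big),$$
meaning that $A$ minus the first $m$ terms lies in $\Psi_m$, for each $m$. Here $a_j(\theta,\eta)$ and $\tilde a_j(\theta,\eta)$ are polynomials in $\eta$ of degree at most $3j$ with smooth coefficients, and the $R_j$ are smoothing and may depend on $\beta$. Expandable families form an algebra. Indeed, for a smooth function $b$ we have $[hD,b]=h\,Db$, the commutator $[b,\Pi]$ is smoothing, and a product of $hD$ and a smoothing operator is $h$ times a smoothing operator.

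\begin{lemma}\label{lem:G}
The operator $G$ is expandable, and $G\sim\sum_jh^jG_j(\theta,hD)$ with
$$G_0=1,\qquad G_1(\theta,\eta)=\int_\RR W_1(x,\theta)\gamma(x-\eta)^2\dd x.$$
\end{lemma}

\begin{proof}
The map $U$ commutes with $D$, and $\|\la x\ra^lUd\|\le C_l\|\la hD\ra^ld\|$. So the remainder in \eqref{eq:W} contributes an element of $\Psi_m$. For a function $b=\sum_lb_l\ee^{il\theta}$, the operator $U^*x^jb\,U$ sends $e_k$ to
$$\sum_lb_l\,\ee^{-(hl)^2/4}\Big(\int_\RR(x+hk+hl/2)^j\gamma(x)^2\dd x\Big)e_{k+l}.$$
The coefficients $b_l$ decay rapidly, and Taylor's formula in $hl$ proves the lemma.
\end{proof}

We write $G^{-1}=1-hG_1+\cdots$ for the inverse of this formal series of differential operators.

\begin{lemma}\label{lem:eval}
Let $A\sim\sum_jh^j(a_j(\theta,hD)\Pi+R_j)$, and let $w$ be the coordinates of $z_\xi$, where $|\xi|\le N^\nu$ and $\nu<1/6$. Then $hWJ^{-1}\la Au_w,u_w\ra$ has an expansion of the form \eqref{eq:thm2}. The polynomials $P_j$ depend neither on $\beta$ nor on the $R_j$.
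\end{lemma}

\begin{proof}
Remainders are covered by \eqref{eq:uw} and \eqref{eq:rem}. Expand the coefficients of $a_j$ in Fourier series, and apply Taylor's formula to $\gamma(x-hk-hl)$ in $hl$. This gives
\begin{equation}\label{eq:ev1}
\la a_j(\theta,hD)\Pi u_w,u_w\ra=\sum_{i<m}\frac{h^i}{i!\,\ell}\sum_{k<0}\Big[(D^ia_j)(\theta,\eta)\,\gamma(x-\eta)\,\partial_\eta^i\gamma(x-\eta)\Big]_{\eta=hk}+\OO(h^{m-1}\la x\ra^{3j}).
\end{equation}
The sums are evaluated by the Euler--Maclaurin formula
\begin{equation}\label{eq:EM}
\frac1\ell\sum_{k<0}f(hk)=\frac1{2\pi h}\int_{-\infty}^0f(\eta)\,\dd\eta+\sum_{i<m}B_ih^if^{(i)}(0)+\OO\big(h^m\|f^{(m+1)}\|_{L^1}\big).
\end{equation}
The constants $B_i$ are bounded in $\beta$, and are determined by $\ell^{-1}\sum_{k<0}\ee^{kt}=(2\pi t)^{-1}+\sum_iB_it^i$. For a smoothing operator with kernel $R(\theta,\theta')$, Taylor's formula for $\gamma(x-hk)$ gives
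\begin{equation}\label{eq:ev2}
\la Ru_w,u_w\ra=\sum_{i+i'<m}\frac{(-h)^{i+i'}}{i!\,i'!}\gamma^{(i)}(x)\gamma^{(i')}(x)\,D_\theta^i(-D_{\theta'})^{i'}R\,\Big|_{\theta'=\theta}+\OO(h^m).
\end{equation}
After multiplication by $h$, the coefficient of $h^j$ is a combination of $\erfc x$ and $\ee^{-x^2}$ with polynomial coefficients of degree at most $3j$. The function $\erfc x$ comes only from the integrals in \eqref{eq:EM}. Finally, $x/\xi$, $\theta$ and $J$ are smooth functions of $h\xi$, and $x=\sqrt2\xi+\OO(h\xi^2)$. Taylor's formula in $h$ and \eqref{eq:W} finish the proof.
\end{proof}

\begin{lemma}\label{lem:first}
With $w$ as in Lemma \ref{lem:eval}, and for any real $\sigma$, the quantity
\begin{equation}\label{eq:first}
\frac{hW}{\varrho J}\bigg[\frac1{2\pi h}\int_{-\infty}^0\big(1-hG_1(\theta,\eta)\big)\gamma(x-\eta)^2\dd\eta+\frac\sigma a\gamma(x)^2\bigg]
\end{equation}
equals the explicit part of \eqref{eq:thm1} with $b_N=\frac16\kappa-\frac5{12}\dn L+2\pi\sigma$, up to $\OO(h^2(\la\xi\ra^6+|\sigma|))$.
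\end{lemma}

\begin{proof}
On $\Gamma$ we have $\partial\zeta=a\overline\bn$, and $\Phi$ is real. The Cauchy--Riemann equations give $\dn\log|\partial\zeta|=-\kappa$ and $\dn|\Phi|=0$. Up to flat terms, $J=|\partial\zeta|^{-2}$ and $(\partial_r^2+\partial_\theta^2)\Omega=4\varrho J$. With $c_1=2\kappa/a$ and $c_3=(\dn L+2\kappa)/(3a)$, it follows that
\begin{equation}\label{eq:jets}
a^2J=1+c_1r+\OO(r^2),\qquad\Omega=r^2+c_3r^3+\OO(r^4),\qquad x=\sqrt2\xi-\frac{h\kappa\xi^2}a+\OO(h^2|\xi|^3).
\end{equation}
Hence
\begin{equation}\label{eq:G1}
W_1=c_1x-c_3x^3,\qquad G_1=c_1\eta-c_3(\eta^3+\tfrac32\eta).
\end{equation}
Integration by parts gives
$$\int_{-\infty}^0G_1\,\gamma(x-\eta)^2\dd\eta=(W_1-3c_3x)\frac{\erfc x}2-\Big(\frac{c_1}2-c_3\frac{2x^2+5}4\Big)\gamma(x)^2.$$
So, up to the stated error, \eqref{eq:first} equals
$$\frac1\pi\bigg[\big(1+h(3c_3-c_1)x\big)\frac{\erfc x}2+h\Big(\frac{c_1}2-c_3\frac{2x^2+5}4+\frac{2\pi\sigma}a\Big)\gamma(x)^2\bigg].$$
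It remains to substitute $x$ from \eqref{eq:jets}, using $(\frac12\erfc)'=-\gamma^2$.
\end{proof}

\section{Density near a regular point}\label{sec:local}

We prove Theorem \ref{thm1}, working in the setting (L).

\subsection{The shape of the first correction}

Let $0<\varepsilon<1/20$ and $\Lambda=N^\varepsilon$. Take a smooth partition of unity $\vartheta_-+\vartheta_0+\vartheta_+=1$ on $\RR$, with supports in $(-\infty,-1]$, $[-2,2]$ and $[1,\infty)$. Let $w$ be the coordinates of $z_\xi$. Split $u=u_w$ as $u_-+u_0+u_+$, where $u_\bullet=\vartheta_\bullet(D/\Lambda)u$.

By Lemma \ref{lem:an}(b), $\sK u_+\approx0$. By Poisson summation, $u_-$ is negligible for $|\theta|\ge\delta$. Put $G'=1-hG_1(\theta,hD)$. This is a differential operator with smooth coefficients, so Lemma \ref{lem:syn}(a) applies to $G'u_-$, with $\varepsilon/2$ in place of $\varepsilon$. As $GG'-1\in\Psi_2$, we get
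$$\sK u_-=G'u_-+\OO(h^{3/2}\la x\ra^6).$$
Since $\sK$ is self-adjoint, it follows that
$$\la\sK u,u\ra=\la G'u_-,u\ra+\la u_0,G'u_-\ra+\la\sK u_0,u_0\ra+\OO(h\la x\ra^6).$$
We compare this with $\la G'\Pi u,u\ra=\la G'u_-,u\ra+\la G'\Pi u_0,u\ra$. The Fourier coefficients of $u$ are bounded, and $u_0$ has $\OO(\Lambda)$ non-zero ones. In the terms containing $u_0$ we may therefore replace $G'$ by $1$, at the cost of $\OO(h\Lambda)$. Thus
$$\la\sK u,u\ra=\la G'\Pi u,u\ra+\la(\sK-\Pi)u_0,u_0\ra+\OO(h\la x\ra^6+h\Lambda).$$
The $\theta$-coordinate of $z_\xi$ is $\OO(h^2\xi^2)=\OO(h)$. Hence
$$u_0=\gamma(x)\varphi+\OO(h\Lambda^{3/2}),\qquad\text{where}\quad\varphi=\ell^{-1/2}\sum_k\vartheta_0(k/\Lambda)e_k,\quad\|\varphi\|^2=\OO(\Lambda).$$
The vector $\varphi$ does not depend on $\xi$. By \eqref{eq:rho}, \eqref{eq:ev1} and \eqref{eq:EM}, the quotient $\rho_n(z_\xi)/\varrho$ equals \eqref{eq:first} up to $\OO(h^2(\la\xi\ra^6+\Lambda^2))$, with
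$$\sigma=a\big(B_0+\la(\sK-\Pi)\varphi,\varphi\ra\big)=\OO(\Lambda).$$
Lemma \ref{lem:first} gives \eqref{eq:thm1}, with $2\varepsilon$ in place of $\varepsilon$. We can make $b_N$ independent of $\varepsilon$ by requiring the error to vanish at $\xi=0$. This changes $b_N$ by $\OO(h\Lambda^2)$.

\begin{remark}
For bounded $x$ and $\theta/h$ the same steps give $\sK u_w=\Pi u_w+\OO(\Lambda^{1/2})$. In the coordinates $(x,y)$ with $y=\theta/h$, the whole correlation kernel therefore converges, up to a cocycle, to the error function kernel $\frac1{2\pi}\int_{-\infty}^0\gamma(x-\eta)\gamma(x'-\eta)\ee^{i\eta(y-y')}\dd\eta$.
\end{remark}

\subsection{The logarithmic bound}

The Fourier coefficients of $\varphi$ are bounded. By Lemma \ref{lem:S}(b), the function $(S-\Pi)\varphi$ is bounded with all its derivatives, and $\la(S-\Pi)\varphi,\varphi\ra=\OO(1)$. We will show that
\begin{equation}\label{eq:Om}
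\la(\sK-S)\varphi,\varphi\ra=\OO(m)
\end{equation}
for every sequence of integers $m=m_N\le\log^2N$ with $m/\log N\to\infty$. Since $m/\log N$ may grow arbitrarily slowly, this implies $b_N=\OO(\log N)$.

Choose a closed disk in $K'$, with center $o$, that meets $\Gamma$ only at $z_0$. The function $E(z)=(z_0-o)/(z-o)$ is holomorphic on $\overline\cD$, with $E(z_0)=1$ and $|E|<1$ elsewhere on $\overline\cD$. So $E^m$ is negligible on $\overline\cD$ outside each fixed neighborhood of $z_0$. Put
$$d_-=E^mS\varphi\in\cH,\qquad d_+=\overline E^{\,m}(1-S)\varphi\in\cH^\perp.$$
These vectors have norm $\OO(\Lambda^{1/2})$, and their $l$-th derivatives are $\OO(\Lambda^{l+1})$.

It follows that $f={\bf 1}(|D|\le N^{1/4})d_-\approx d_-$. By Taylor's formula for the exponential, $d=\ee^{(hD)^2/2}f$ is negligible for $|\theta|\ge\delta$, and $d=d_-+\OO(h^2\Lambda^3)$. The holomorphic extension of $Sf/\Phi$ is, up to a negligible error, $E^m$ times a function that is $\OO(\Lambda)$. So Lemma \ref{lem:syn}(b) applies. As $G-1\in\Psi_1$, it gives $\sK d_-=d_-+\OO(h\Lambda^{1/2})$.

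Next let $\|p\|=1$. Lemma \ref{lem:an}(a) at $x=0$ gives
$$\la\cC p,\ee^{-(hD)^2/2}d_+\ra\approx\pi^{1/4}h^{1/2}\,\la\Phi E^m\chi\chi_0\,p\,\ee^{-Ng},(1-S)\varphi\ra.$$
The right side is negligible by Lemmas \ref{lem:basic}(a) and \ref{lem:S}(a), because $\dbar(\chi\chi_0)$ vanishes near $z_0$. Hence $\sK d_+=\OO(h^2\Lambda^3)$.

We have shown that $(\sK-S)d_\pm=\OO(h\Lambda^{1/2})$. The remaining part of $\varphi$ is
$$d_0=\varphi-d_--d_+=(1-E^m)S\varphi+(1-\overline E^{\,m})(1-S)\varphi.$$
For $|\theta|\le\ell/2$, summation by parts shows that $\varphi$ and $\Pi\varphi$ are $\OO(1/|\theta|)$, and hence so is $S\varphi$. Also $|1-E^m|\le C\min(1,m|\theta|)$. Therefore $|d_0|\le C\min(m,1/|\theta|)$ and $\|d_0\|^2=\OO(m)$. Since $\sK-S$ is bounded and self-adjoint,
$$\la(\sK-S)\varphi,\varphi\ra=\la(\sK-S)d_0,d_0\ra+\OO(h\Lambda)=\OO(m).$$
This is \eqref{eq:Om}.

\subsection{Sharpness}

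Let $T=1$. Let $V=1+\log|z|^2$ on the annulus $2\le|z|\le3$, and $V=|z|^2$ elsewhere. Then $\mu$ and $\check V$ are those of the Ginibre potential $|z|^2$, and $K$ is the unit disk. The monomials are orthogonal, and their norms are at least their Ginibre norms. For $1\le j\le\frac1{10}\log N$, the squared Ginibre norm of $z^{n-j}$ is of order $N^{-1/2}\ee^{-N}$, by Stirling's formula. Its squared norm for $V$ is at least
$$2\pi\ee^{-N}\int_2^3t^{1-2j}\dd t\ge9^{-j}\ee^{-N}\ge N^{-1/4}\ee^{-N}.$$
Each of these monomials thus lowers $\rho_n(1)$ by at least $c'N^{-1/2}$, with $c'>0$, from its Ginibre value $\frac1{2\pi}+\OO(N^{-1/2})$. So $\limsup b_N/\log N<0$, and the proof of Theorem \ref{thm1} is complete.

\section{The Szeg\H o kernel near the diagonal}\label{sec:szego}

From now on we are in the setting (G). In this section the measure on $\partial K$ is $\dd s$, and $\beta\in\RR_0^q$ is arbitrary. Let $\cH_\beta$ be the closure of the boundary values of the holomorphic functions in $\cF_\beta$. For a smooth real function $f$ on $\partial K$, let $S_\beta^f$ be the orthogonal projection onto $\ee^{f/2}\cH_\beta$. We omit $f$ when it is zero. Multiplication by $a^{1/2}$ is unitary from $L^2(\dd\theta)$ to $L^2(\dd s)$, and carries $S$ to $S_\beta^{-L/2}$.

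The proof of Lemma \ref{lem:S} works for any smooth positive weight, and
\begin{equation}\label{eq:half}
\frac{\sqrt{a(s)a(s')}}{\theta(s)-\theta(s')}=\frac1{s-s'}+\OO(s-s').
\end{equation}
So, for small $t\ne0$, the Hermitian kernel of $S_\beta^f$ has the form
\begin{equation}\label{eq:diag}
S_\beta^f\big(s+\tfrac t2,s-\tfrac t2\big)=\frac1{2\pi it}+\sigma_\beta^f(s)+it\,\varsigma_\beta^f(s)+\OO(t^2),
\end{equation}
with smooth real functions $\sigma_\beta^f$ and $\varsigma_\beta^f$. Put
$${\bf m}(f)=-\frac1{4\pi}\int_{\partial K}f\,\bw\,\dd s=\Big(-\frac1{4\pi}\int_{\partial K_j}\dn f^H\dd s\Big)_{j=1}^q\in\RR_0^q.$$
We regard $c\in\RR^q$ also as the function equal to $c_j$ on $\partial K_j$. Then ${\bf m}(c)=\sC c$.

\begin{prop}\label{prop:szego}
With $\alpha=\beta+{\bf m}(f)$ in \eqref{eq:X}, we have
\begin{equation}\label{eq:sigma}
2\pi\sigma_\beta^f=-\tfrac12\kappa-\tfrac12\dn f^H+\EE Y.
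\end{equation}
With $\alpha=\beta$, we have
\begin{equation}\label{eq:varsigma}
4\pi\varsigma_\beta=\tfrac16\kappa^2-\kappa\,\EE Y+\EE(Y^2)-\cB.
\end{equation}
\end{prop}

Expressions for Szeg\H o kernels by theta functions are classical \cite[Chapter VI]{Fay}. We give a direct proof in the present normalization.

\begin{proof}
{\em Step 1: symmetries.} Let $f^*$ be the multivalued harmonic conjugate of $f^H$. The function $\ee^{(f^H+if^*)/2}$ has the monodromy of $\varpi_{{\bf m}(f)}$. Hence $\ee^{f/2}\cH_\beta=\ee^{-if^*/2}\cH_{\beta+{\bf m}(f)}$. Since $\partial_sf^*=\dn f^H$, formula \eqref{eq:diag} gives
\begin{equation}\label{eq:gauge}
\sigma_\beta^f=\sigma_{\beta+{\bf m}(f)}-\frac1{4\pi}\dn f^H.
\end{equation}
The orthogonal complement of $\cH_0$ is $\overline{\bt\cH_0}$ (see \cite{Bell}), so that of $\cH_\beta$ is $\overline{\bt\cH_{-\beta}}$. Off the diagonal this means $-S_\beta(s,s')=\overline{\bt(s)}\,\bt(s')\,\overline{S_{-\beta}(s,s')}$, and therefore $\sigma_\beta+\sigma_{-\beta}=-\kappa/2\pi$. Thus $\hat\sigma_\beta=\sigma_\beta+\kappa/4\pi$ is odd in $\beta$. It is also periodic with respect to $\ZZ_0^q=\ZZ^q\cap\RR_0^q$, because $\cH_\beta$ is.

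{\em Step 2: variation of the weight.} The operator $A=\ee^{\epsilon f/2}S_\beta\ee^{-\epsilon f/2}$ is an idempotent with range $\ee^{\epsilon f/2}\cH_\beta$, and $A-S_\beta$ is smoothing. The Kerzman--Stein formula \cite{KS}, $S_\beta^{\epsilon f}=A(1+A-A^*)^{-1}$, shows that $S_\beta^{\epsilon f}-S_\beta$ is a smoothing operator that depends smoothly on $\epsilon$, with
\begin{equation}\label{eq:var}
\partial_\epsilon S_\beta^{\epsilon f}\big|_{\epsilon=0}=\tfrac12\big((1-S_\beta)fS_\beta+S_\beta f(1-S_\beta)\big).
\end{equation}
Taking $f=c$ in \eqref{eq:gauge}, we see in the same way that $\sigma_\beta$ is smooth in $\beta$. For a second real function $f_1$, we get from \eqref{eq:gauge} and \eqref{eq:var}
$$\partial_\epsilon\int f_1\,\sigma_{\beta+\epsilon{\bf m}(f)}\dd s\,\Big|_{\epsilon=0}=\re\tr\big(S_\beta f_1(1-S_\beta)fS_\beta\big)+\frac1{4\pi}\int f_1\,\dn f^H\dd s.$$
The right side is symmetric in $f$ and $f_1$. Hence it vanishes when ${\bf m}(f_1)=0$. For such $f_1$ the integral $\int f_1\hat\sigma_\beta\,\dd s$ is constant in $\beta$, and it is zero because it is odd. So $\hat\sigma_\beta$ is a linear combination of the functions $\dn\omega_j$, that is,
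\begin{equation}\label{eq:span}
\hat\sigma_\beta=-\frac1{4\pi}\,\bw\cdot\sC^{-1}{\bf x}(\beta),\qquad\text{where}\quad{\bf x}(\beta)=\Big(\int_{\partial K_j}\hat\sigma_\beta\,\dd s\Big)_{j=1}^q\in\RR_0^q.
\end{equation}

{\em Step 3: the theta function.} Take $\beta=0$, and transport $\Pi$ to $L^2(\dd s)$. For $c\in\CC^q$ put
$$A_c=1-S_0+\ee^cS_0,\qquad Z(c)=\det(\ee^{-c\Pi}A_c).$$
Since $A_c-\ee^{c\Pi}=(\ee^c-1)(S_0-\Pi)$ is of trace class, $Z$ is entire and $2\pi i$-periodic in each variable. For real $c$ the operator $A_c$ is invertible, and $\ee^cS_0A_c^{-1}=\ee^{c/2}S_0^c\,\ee^{-c/2}$. As $c$ commutes with $\Pi$, it follows that
$$\partial_{c_j}\log Z=\tr\big((\partial_{c_j}A_c)A_c^{-1}-{\bf 1}_{\partial K_j}\Pi\big)=\tr\big({\bf 1}_{\partial K_j}(S_0^c-\Pi)\big).$$
On each curve the constant term of the kernel of $\Pi$ integrates to $\ell B_0=-1/2$, and $\int\kappa\,\dd s=\pm2\pi$. By \eqref{eq:gauge} we obtain $\nabla\log Z(c)={\bf x}(\sC c)+\sC c+\bj_0$, with a constant $\bj_0\in\ZZ^q$. So $Z_1(c)=\ee^{-\bj_0\cdot c}Z(c)$ satisfies
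\begin{equation}\label{eq:Z}
Z_1(c)=\sum_{\bj\in\ZZ^q}\pi_\bj\,\ee^{\bj\cdot c},\qquad\nabla\log Z_1(c)={\bf x}(\sC c)+\sC c.
\end{equation}
This gradient lies in $\RR_0^q$, so $\pi_\bj=0$ unless $\bj\in\ZZ_0^q$. It is odd, so $Z_1$ is even. Let $\bj\in\ZZ_0^q$ and $c'=\sC^{-1}\bj$. The periodicity of ${\bf x}$ gives
$$Z_1(c+c')=Z_1(c)\,\ee^{\bj\cdot(c+c'/2)},$$
where the constant factor is found by setting $c=-c'/2$. Comparing the coefficients of $\ee^{\bj\cdot c}$ gives $\pi_\bj=\pi_0\exp(-\frac12\bj\cdot\sC^{-1}\bj)$. Now \eqref{eq:Z} at $c=\sC^{-1}\beta$ says that ${\bf x}(\beta)=\EE X$ for $\alpha=\beta$. With \eqref{eq:gauge} and \eqref{eq:span}, this proves \eqref{eq:sigma}.

{\em Step 4: the next coefficient.} Let $f$ vanish near $s$. By \eqref{eq:var},
$$\partial_\epsilon\sigma_\beta^{\epsilon f}(s)\big|_{\epsilon=0}=-\int|S_\beta(s,s')|^2f(s')\,\dd s'.$$
We compute the same derivative from \eqref{eq:sigma}. By \eqref{eq:Z}, the differential of $\EE X$ in $\alpha$ is ${\rm Cov}(X)\sC^{-1}-1$. Hence, for $s'\ne s$,
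$$4\pi^2|S_\beta(s,s')|^2=\pi\sH(s,s')+\tfrac14\,\bw(s)\cdot\sC^{-1}\bw(s')-{\rm Cov}\big(Y(s),Y(s')\big).$$
Let $t=s-s'\to0$. By \eqref{eq:diag}, the left side is $t^{-2}+(2\pi\sigma_\beta)^2-4\pi\varsigma_\beta+o(1)$. Also $|z(s)-z(s')|^{-2}=t^{-2}+\kappa^2/12+o(1)$. So the limit defining $\cB$ exists, and
$$4\pi\varsigma_\beta=(\EE Y-\kappa/2)^2+{\rm Var}\,Y-\cB-\kappa^2/12.$$
This is \eqref{eq:varsigma}.
\end{proof}

\section{Density near the boundary of a regular droplet}\label{sec:global}

\subsection{Proof of Theorem \ref{thm2}}

We return to the measure $\dd\theta$. Put
$$\Theta=\exp\big(\tfrac12\min((hD)^2,1)\big),\qquad\widetilde S=\Theta S\Theta^{-1}=\Pi+\Theta(S-\Pi)\Theta^{-1}.$$
The operator $\widetilde S$ is an idempotent with range $\Theta\cH$. Taylor's formula for its matrix entries shows that $\widetilde S\sim S+\sum_{j\ge2}h^jR_j$ with smoothing $R_j$, and similarly for $\widetilde S^*$.

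\begin{lemma}\label{lem:two}
We have $\sK\approx\sK\widetilde S^*$. Moreover $\sK Gd\approx d$ for every moderate $d\in\Theta\cH$.
\end{lemma}

\begin{proof}
Let $p\in\cP_n$ have norm one. The function $p\,\ee^{-Ng}$ is holomorphic in $\cD$ and belongs to $\cF_\beta$. By Lemma \ref{lem:an}(a) at $x=0$, the vector $\ee^{-(hD)^2/2}\cC p$ is negligibly close to $\cH$. It differs from $\Theta^{-1}\cC p$ only in the frequencies $|k|\ge1/h$. The positive part of the difference is negligible by Lemma \ref{lem:an}(b). The negative part is negligibly close to $\cH$ by Lemma \ref{lem:S}(b). Hence $\widetilde S\cC\approx\cC$, which gives the first claim.

For the second claim, split $\Theta^{-1}d\in\cH$ as $f_-+f_0+f_+$ at the frequencies $\pm N^{1/4}$. Lemma \ref{lem:S}(b) gives $f_+\approx0$ and $Sf_-\approx f_-$, and therefore $Sf_0\approx f_0$. Now apply Lemma \ref{lem:syn}(a) to $\Theta f_-$ and Lemma \ref{lem:syn}(b) to $\Theta f_0$.
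\end{proof}

Define
$$M=\widetilde S^*G\widetilde S+(1-\widetilde S^*)(1-\widetilde S),\qquad\sK_m=\widetilde S\sum_{j<m}(1-M)^j\,\widetilde S^*.$$
Then $1-M\in\Psi_1$ and $\widetilde S^*G\widetilde S=\widetilde S^*M$, so that
$$\widetilde S^*G\,\sK_m=\widetilde S^*-\widetilde S^*(1-M)^m\widetilde S^*.$$
Let $w$ be the coordinates of $z_\xi$. The vector $d=\sK_mu_w$ is moderate and lies in $\Theta\cH$. Lemma \ref{lem:two} gives $d\approx\sK Gd\approx\sK\widetilde S^*Gd$. By the last display and \eqref{eq:rem},
\begin{equation}\label{eq:Km}
\sK u_w=\sK_mu_w+\OO(h^{m-1/2}\la x\ra^{3m}).
\end{equation}

The operator $\sK_m$ is expandable. We compute its expansion modulo the ideal of series $\sum_{j\ge2}h^jR_j$ with smoothing $R_j$. By \eqref{eq:G1}, $G_1(\theta,0)=0$. So this ideal contains $[G,\Pi]$ and all products of $G-1$ with a smoothing operator, as well as $\widetilde S-S$ and $\widetilde S^*-S$. Modulo the ideal, $M$ equals $1+(G-1)\Pi$, whose inverse is $1+(G^{-1}-1)\Pi$. Hence, up to $\Psi_m$,
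\begin{equation}\label{eq:Kexp}
\sK_m=G^{-1}\Pi+(S-\Pi)+\sum_{2\le j<m}h^jR_j,
\end{equation}
where $G^{-1}$ is truncated at order $m$. The $R_j$ are new smoothing operators, which depend on $N$ only through $\beta$. Now \eqref{eq:rho}, \eqref{eq:Km} and Lemma \ref{lem:eval} give \eqref{eq:thm2}.

By \eqref{eq:ev1}--\eqref{eq:ev2}, the terms $j=0,1$ of $\rho_n/\varrho$ are those of \eqref{eq:first} with $\sigma/a=B_0+(S-\Pi)(\theta,\theta)$. This number is the constant term of the kernel of $S$ at the diagonal. By \eqref{eq:half}, $\sigma=\sigma_\beta^{-L/2}(z_0)$. Lemma \ref{lem:first} and \eqref{eq:sigma} give \eqref{eq:b}. \qed

\subsection{Proof of Theorem \ref{thm3}}

Here $\theta=\sqrt2\,s$, and we take $\Phi=2^{-1/2}$. We evaluate \eqref{eq:Kexp} by \eqref{eq:ev1}--\eqref{eq:ev2}, and collect the terms of $\rho_n$ up to order $h^2$. The operators $h^jR_j$ with $j\ge2$ first contribute at order $h^3$. So do the endpoint terms of \eqref{eq:EM} for $(G^{-1}-1)\Pi$, because $G_1(\theta,0)=0$. Two groups of terms remain.

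The first group consists of $S-\Pi$ and the endpoint terms for $\Pi$. With $t=\theta-\theta'$, the kernel of $\Pi$ is $(2\pi it)^{-1}+B_0+iB_1t+\cdots$. So these terms combine into the coefficients of \eqref{eq:diag}, and they contribute
$$h\sqrt{2/\pi}\ \ee^{-N\Omega}\,\big(\sigma_\beta+2h\xi\,\varsigma_\beta\big)$$
to $\rho_n$. By \eqref{eq:jets}, $N\Omega=2\xi^2-\frac23h\kappa\xi^3+\OO(h^2\xi^4)$. By Proposition \ref{prop:szego}, the coefficient of $h^2$ in this contribution is
$$\frac{\ee^{-2\xi^2}}{\sqrt{2\pi^3}}\Big[\tfrac23\kappa\xi^3\big(\EE Y-\tfrac12\kappa\big)+\xi\big(\tfrac16\kappa^2-\kappa\,\EE Y+\EE(Y^2)-\cB\big)\Big].$$

The second group consists of the integrals in \eqref{eq:EM}. They depend only on the Taylor series of $\zeta$, $J$ and $\Omega$ at $z_0$. These series are determined by the curve, through the Cauchy--Riemann equations and the Cauchy problem $\partial\dbar\Omega=1$, $\Omega=\dn\Omega=0$. Give $\partial_s^l\kappa$ the weight $l+1$. By scaling, $W_j$ is a universal polynomial of weight $j$ in $\kappa$ and its derivatives. The same holds for the coefficients of $h^j$ in $J$ and in $x$. Each $\theta$-derivative in Section \ref{sec:red} comes with a factor $h$. So the coefficient of $h^2$ in this group has weight two.

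Consequently the coefficient of $N^{-1}$ in \eqref{eq:thm2} differs from the one in \eqref{eq:thm3} by $f_1(\xi)\kappa^2+f_2(\xi)\partial_s\kappa$, with functions $f_1,f_2$ that do not depend on $V$. Replacing $V(z)$ by $V(\overline z)$ reverses the sign of $\partial_s\kappa$ and leaves everything else unchanged. Hence $f_2=0$. For $V=|z|^2$ we have $Y=\cB=0$, and \eqref{eq:LR} with $t=0$ gives $f_1=0$. The terms of order $1$ and $N^{-1/2}$ are given by Theorem \ref{thm2}.

It remains to improve the error term, for which we show that $P_j=0$ for $j\ge1$. Let $0<\nu'<1/6$ and $\xi=-N^{\nu'}$. Near $z_\xi$ write $V(z)=|z-z_\xi|^2+2\re f(z)$ with $f$ holomorphic. Let $\tilde q$ be $(N/\pi)\ee^{Nf}$ times a radial cutoff about $z_\xi$ of radius $h|\xi|/2$. Its support lies in $K$. By the mean value property, $\la p,\tilde q\ra$ equals $p(z_\xi)\ee^{-Nf(z_\xi)}$ times a constant negligibly close to $1$. By Lemma \ref{lem:basic}(b), $\tilde q$ is negligibly close to $\cP_n$. Therefore $\rho_n(z_\xi)\approx\|\tilde q\|^2/N\approx1/\pi$.

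If $j\ge1$ were the first index with $P_j\ne0$, then \eqref{eq:thm2} with $m=j+1$ would give $P_j(-N^{\nu'})=\OO(hN^{3(j+1)\nu'})$. This is impossible for small $\nu'$. So each term of \eqref{eq:thm2} with $j\ge3$ is $\OO(h^3)$, uniformly in $\xi$. Finally we choose $m$ so large that $(hN^{3\nu})^m\le h^3$. \qed

\subsection{Proof of Corollary \ref{cor}}

The criterion is read off from \eqref{eq:thm3}. On a simply connected component of $\widehat\CC\setminus K$ every $\omega_j$ is constant, so $Y=0$ on its boundary.

Let $q=2$. On the boundary of the doubly connected component, $Y(z_0)$ is a fixed non-zero multiple of $X_1$, by Hopf's lemma. The mean of $X_1$ is a fixed non-zero multiple of the logarithmic derivative of
$$\alpha_1\mapsto\sum_{j\in\ZZ}\ee^{-(j-\alpha_1)^2/(2\sC_{11})},$$
evaluated at $\alpha_1=n\tau_1/T$. By Poisson summation and Jacobi's triple product, this function is a strictly increasing function of $\cos2\pi\alpha_1$, with positive derivative. So $\EE X_1$ vanishes exactly when $2\alpha_1\in\ZZ$. Thus $\EE Y\to0$ if and only if the distance from $2n\tau_1/T$ to $\ZZ$ tends to zero. Comparing $n$ and $n+1$, we see that this means $2\tau_1/T\in\ZZ$, that is, $\tau_1=T/2$. \qed

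\section{Discussions}\label{sec:disc}

\subsection{Two examples}

Suppose that $z_0$ borders a simply connected component of $\widehat\CC\setminus K$, and let $\psi$ map that component conformally onto the exterior of the unit disk. There $\bw=0$ and $\pi\sH(z,w)=|\psi'(z)\psi'(w)|/|\psi(z)-\psi(w)|^2$. Hence
$$\cB=-\frac16\re\bigg[\bn^2\bigg(\frac{\psi'''}{\psi'}-\frac32\Big(\frac{\psi''}{\psi'}\Big)^2\bigg)\bigg],$$
and a Schwarzian derivative appears, as in \cite{BHWY}. For the ellipse this expression equals $\partial_s^2\kappa/(12\kappa)-(\partial_s\kappa)^2/(9\kappa^2)$. So \eqref{eq:thm3} gives back \eqref{eq:LR}, with the error improved to $\OO(N^{-3/2})$. Only the case $t=0$ of \eqref{eq:LR} was used in the proof.

Next let $K$ consist of two disjoint closed disks, with centers $o_1,o_2$ and radii $r_1\ne r_2$, and let $T=r_1^2+r_2^2$. On a slightly larger closed disk about $o_1$ put
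$$V(z)=|z-o_1|^2-r_1^2+r_1^2\log r_1^2+r_2^2\log|z-o_2|^2.$$
Define $V$ symmetrically about $o_2$, and let $V=+\infty$ elsewhere. Then $K$ is a regular droplet with $\varrho=1$ and $\tau_j=r_j^2$. By Corollary \ref{cor}, the conjectured first correction fails at every point of its real analytic boundary.

\subsection{The number of particles outside $K$}

In the setting of Theorem \ref{thm3}, consider $n_{\rm out}=N\int_{\CC\setminus K}\rho_n\,\dd A$. By Lemma \ref{lem:basic}(a), the region beyond $\xi=N^\nu$ makes a negligible contribution. We integrate \eqref{eq:thm3} against $\sqrt N(1+\kappa\xi/\sqrt N)\,\dd\xi\,\dd s$. At order one the curvature terms cancel, and $\int_{\partial K}Y\dd s=2\pi\sum_jX_j=0$. With $|\partial K|$ the length of the boundary, we obtain
$$n_{\rm out}=\frac1{(2\pi)^{3/2}}\bigg[\sqrt N\,|\partial K|+\frac1{\sqrt N}\int_{\partial K}\Big(\frac{\EE(Y^2)-\cB}2+\frac{\kappa\,\EE Y}6-\frac{\kappa^2}{12}\Big)\dd s\bigg]+o(N^{-1/2}).$$
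This extends the formula found for the ellipse in \cite{LR}.

\subsection{Critical droplets}

When the droplet has singular points, or when $V$ touches $\check V$ outside $K$, Theorem \ref{thm1} bounds $b_N$ but does not identify it. The example in Section \ref{sec:local} shows that $b_N$ then depends on more than the behavior of $V$ near $K$. We have not determined it for droplets with cusps or double points.

\end{document}
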